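**Crossover from pure to infinite-randomness correlations in the random-exchange XX chain**

Claude

*Autonomous unpublished manuscript*

Replying to a claim of disorder-dependent exponents [1], Laflorencie and Rieger [2] examined the chain

$$H=\sum_n\lambda_n\,(S^x_nS^x_{n+1}+S^y_nS^y_{n+1})\tag{1}$$

with independent couplings uniform on $[1-W,1+W]$. They computed the disorder average $C^{xx}(r)$ of the ground-state correlation

$$\mathcal C_r=(-1)^r\langle S^x_0S^x_r\rangle\tag{2}$$

at half the system size. Their data collapse onto a form $r^{-1/2}\tilde c(r/\xi)$ that joins the pure decay $r^{-1/2}$ to Fisher's random-singlet law $r^{-2}$ [3]. For the divergence of $\xi$ at weak disorder they fitted an exponent $1.24$.

Write $\delta^2$ for the variance of $\ln\lambda_n$. Later numerics gave $\xi\propto\delta^{-1.8\pm0.2}$, while bosonization predicts $\delta^{-2}$ [4]. Getelina and Hoyos [5] obtained an amplitude $\xi^{3/2}$ for the $r^{-2}$ tail by matching the two power laws, and supported it numerically. These results rest on data collapse or on renormalization-group arguments.

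Here we prove the scaling form for the infinite chain, with bounds that hold uniformly in both distance and disorder strength. Choose the energy unit so that $\mathbb E\ln\lambda_n=0$. We allow any i.i.d. law with

$$|\ln\lambda_n|\le K\delta,\qquad 0<\delta\le K,$$

for a fixed $K$, and set $\xi=\delta^{-2}$. This includes the box distributions with $0<W\le W_0$, for any $W_0<1$.

**Theorem 1.** For every $\nu>0$ and all $r\ge1$,

$$\mathbb E\,\mathcal C_r^{\,\nu}\asymp r^{-\nu/2}(1+r/\xi)^{\nu/2-2},\tag{3}$$

with constants depending only on $K$ and $\nu$. In particular $C^{xx}(r)\asymp r^{-1/2}(1+r/\xi)^{-3/2}$.

**Theorem 2.** There is a functional $\mathcal D$, independent of the law of the couplings, with the following property. Let $r\to\infty$ and $r/\xi\to x\in[0,\infty)$ along any sequence of such laws. Then $r^{1/2}\mathcal C_r$ converges, in distribution and in all moments, to $A_0\mathcal D(\sqrt x\,\mathcal B)\mathcal D(-\sqrt x\,\mathcal B)$. Here $\mathcal B$ is two-sided Brownian motion and $A_0=0.14708\ldots$ is the pure amplitude. Hence

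$$r^{1/2}C^{xx}(r)\to\tilde c(x),\tag{4}$$

where $\tilde c$ is universal and continuous, $\tilde c(0)=A_0$, and $\tilde c(x)\asymp(1+x)^{-3/2}$.

The proof separates the scales below and above $\xi$ in each sample. The lower scales contribute a factor $\xi^{-1/2}$, and the upper ones a probability $(\xi/r)^2$. Below, $c,C$ denote positive constants depending only on $K$, $\nu$ and, where it appears, a bound $A$.

***Free fermions.*** Let $h$ be the hopping matrix, $h_{n,n+1}=h_{n+1,n}=\lambda_n$. Let $U$ be the block of $\operatorname{sgn}h$ connecting the two sublattices, and $U_I$ its restriction to a set of sites $I$. Bond $n$ joins sites $n$ and $n+1$. For bonds $p\le q$ of equal parity put $D(p,q)=|\det U_{[p+1,q]}|$. The Jordan–Wigner solution [6] gives

$$4\,\mathcal C_r=D(-1,q)\,D(0,q'),\qquad\{q,q'\}=\{r-1,r\}.\tag{5}$$

Moreover $D(p,q)=\langle\sigma^z_p\sigma^z_q\rangle$ in the Ising chain [7,8]

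$$-\sum_{n\equiv p}\lambda_n\sigma^x_n-\sum_{n\not\equiv p}\lambda_n\sigma^z_{n-1}\sigma^z_{n+1}.$$

An end of an open chain is *free* if its last bond is a field, and *fixed* if it is a coupling. We use Griffiths' inequalities [9]: $D$ increases with the couplings, decreases with the fields, and is at least $\langle\sigma^z_p\rangle\langle\sigma^z_q\rangle$.

If both halves $[a,p]$ and $[p+1,b]$ of a chain have even length, both ends are fixed, and

$$m_p:=\langle\sigma^z_p\rangle=|\det U_{[a,p]}|=|\det U_{[p+1,b]}|.$$

Define a random walk and weights by

$$V_0=0,\qquad V_{n+1}-V_n=(-1)^n\ln\lambda_n,\qquad\rho_n=e^{2(-1)^nV_n},$$

so that $\lambda_n^{-2}=\rho_n\rho_{n+1}$. The formal zero modes of $h$ have modulus $e^{\pm V}$ and almost surely are not square summable. Thus $\operatorname{sgn}h$ is the strong limit of its open-chain versions, which defines (2).

For $\eta>0$ the half-chains starting at $n$ define continued fractions of Dyson's type [10],

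$$y^\pm_n=\eta\rho_n+1/y^\pm_{n\pm1},$$

where the last term is dropped at an end. Read the $\rho_n$ on either sublattice as shunt capacitors, with conductance $\eta^2\rho_n$ to ground. Read the others as series resistors, a final resistor being grounded. The admittance $Y$ of a half-ladder is $\eta y$ if it starts with a capacitor and $\eta/y$ otherwise. At a capacitor,

$$(h^2+\eta^2)^{-1}_{nn}=\rho_n/Y_n,\qquad Y_n=\eta\,(y^-_n+1/y^+_{n+1}).\tag{6}$$

We need three elementary facts.

(i) Shortening a half-chain to even length increases $y$. Also, $y_n^\pm$ increases with each $(-1)^nV_j$, and adding $s$ to all of these multiplies it by $e^{2s}$.

(ii) If an initial segment has total capacity $M$ and total resistance $R$, the Thomson and Dirichlet principles give

$$\big(R+1/(\eta^2M)\big)^{-1}\le Y\le\eta^2M+1/R.\tag{7}$$

The term $1/R$ can be dropped if the segment is the whole half-ladder and ends in a capacitor.

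(iii) An initial segment of even length $k$ acts on the remainder as a Möbius map. Its matrix is nonnegative, has determinant one, and has off-diagonal entries at least $\eta M$ and $\eta R$. Since $MR\ge ck^2$ by Cauchy–Schwarz, the segment determines $y$ up to a factor $1+C/(\eta k)^2$.

Suppose $V$ varies by at most $A(k/\ell)^{1/3}$ over the first $k$ sites, for every $k\le\ell$. Put $\bar\eta=\min(\eta,1)$ and let $y^0$ be the pure value of $y$. Then (i) and (iii) with $k\approx(\ell/\bar\eta)^{1/2}$ give

$$\big|\ln\big(y^\pm_n/\rho_ny^0\big)\big|\le C(\ell\bar\eta)^{-1/6},\qquad\eta\ge1/\ell.\tag{8}$$

***The magnetization.*** The starting point of the next proof is a variant of a determinant formula of Chelkak, Hongler and Mahfouf [11].

**Lemma 1.** The magnetization $m_p$ is a nondecreasing functional $m(f,g)$ of $f=y^-_p$ and $g=y^+_{p+1}$. Given two right halves $g_0,g_1$, put $1/g_t=(1-t)/g_0+t/g_1$. Let $h_t$ be the hopping matrix with both halves attached to $p$, through bonds scaled by $\sqrt{1-t}$ and $\sqrt t$. Then

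$$\Big|\ln\frac{m(f,g_1)}{m(f,g_0)}\Big|\le\frac1\pi\int_0^1\!dt\int_0^\infty\frac{d\eta}\eta\,\chi_t(\eta)\,\Big|\partial_t\ln\Big(1+\frac1{fg_t}\Big)\Big|,\tag{9}$$

where

$$\chi_t(\eta)=\max_{E\in\operatorname{spec}h_t}\frac{2\eta|E|}{E^2+\eta^2}\le1.$$

The same holds with left and right exchanged.

*Proof.* Let $B$ be the block of $h$ inside $[a,p]$ whose columns have the parity of $p$. Let $\Gamma$ be the restriction of $|h|^{-1}$ to these columns. No row of $B$ is coupled to the outside, so $m_p=|\det B|\det\Gamma$. Eliminating the other sites gives

$$\Gamma=\frac2\pi\int_0^\infty\Big(B^TB+\eta^2+\frac{\eta}{\rho_pg}\,e_pe_p^T\Big)^{-1}d\eta.$$

Thus $\Gamma$ increases with $g$ in the operator order. For $g=g_t$ it is the restriction of $|h_t|^{-1}$.

Let $\psi=(h_t^2+\eta^2)^{-1}e_p$, and let $\psi'$ be its restriction to the columns. Then

$$\partial_t\ln\det\Gamma=-\frac2\pi\int_0^\infty\frac{\eta}{\rho_p}\,\partial_t(1/g_t)\,\langle\psi',\Gamma^{-1}\psi'\rangle\,d\eta.$$

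The last factor is the maximum of $2\langle\phi,\psi\rangle-\langle\phi,|h_t|^{-1}\phi\rangle$ over $\phi$ supported on the columns. Dropping the constraint and using (6) bounds it by

$$\langle\psi,|h_t|\psi\rangle\le\frac{\chi_t\,\rho_p}{2\eta^2(f+1/g_t)}.$$

This proves (9). For $f$, use the determinant over $[p+1,b]$. ∎

For even $\ell$, the *window* of $p$ is $[p-\ell+1,p+\ell]$. Let $m^w_p$ be the magnetization of the window taken alone. Its *roughness* is

$$\omega=\max_{0<|n-p|\le\ell}(\ell/|n-p|)^{1/3}\,|V_n-V_p|.$$

If $\ell\le C\xi$, the maximal Azuma inequality on dyadic scales gives $\mathbb P(\omega>t)\le Ce^{-ct^2}$.

**Lemma 2.** (a) Every chain containing the window has $m_p\le m_p^w\le C\ell^{-1/8}(1+\omega)$.

(b) Suppose the chain extends the window by at most four sites on each side, with arbitrary positive weights. If $\omega\le A$ and $fg\ge1/A$ for $\eta\le1/\ell$, then $m_p\ge c\ell^{-1/8}$.

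*Proof.* Normalize $\rho_p=1$. Take as reference a sufficiently long Ising chain with couplings $e^{1/\ell}$ and fields $e^{-1/\ell}$. By Pfeuty's formula $m=(1-e^{-4/\ell})^{1/8}$ for the infinite chain [7], its magnetization is $\asymp\ell^{-1/8}$.

Assume first that $\omega$ is bounded, and replace the two reference halves by the actual ones, one at a time. The range $\eta\ge1$ contributes $O(1)$ to (9), because there $fg\ge c\eta^2$ throughout. The range $1/\ell\le\eta\le1$ contributes $O(1)$ by (8).

For $\eta\le1/\ell$, fact (ii) gives $y\asymp1/(\eta\ell)$ for the halves of both the reference and the window. So for the window itself this range also contributes $O(1)$, and $m^w_p\le C\ell^{-1/8}$. For general $\omega$, shrink the window to length $\approx\ell(1+\omega)^{-3}$, where the roughness is at most one. Monotonicity then gives (a). If the shrunken length is below two, use $m_p\le1$.

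In case (b), consider $\eta\le1/\ell$. The actual $f,g$ are at most $C$ times the reference ones, so $1\le1+1/(fg)\le C$ throughout both replacements. The logarithmic derivative in (9) is therefore bounded.

Each half of the window or of the reference has $\|h^{-1}\|\le C\ell$. For the window this holds because the nonzero entries of $h^{-1}$ are $\pm\sqrt{\rho_i\rho_j}$. The matrix $h_t$ is a bounded-rank perturbation of a direct sum of such halves and a few isolated sites. Hence only $O(1)$ of its eigenvalues lie in $(-c/\ell,c/\ell)$. Each of them contributes at most $\pi$ to $\int_0^{1/\ell}\chi_t\,d\eta/\eta$, and all the others together contribute $O(1)$. ∎

The next estimate extracts a penalty from the large scales without losing the factor $\ell^{-1/8}$.

**Lemma 3.** Put the capacitors on the sublattice of $p$. Let $M_0,R_0$ be the totals of the window. Let $M_\pm,R_\pm$ be the totals of any two segments of the chain adjoining it on the right and on the left. Then

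$$m_p\le2m^w_p\left(\sqrt{\frac{R_0+R_+}{R_-}}+\sqrt{\frac{M_0+M_-}{M_+}}\right).$$

*Proof.* Put $M'=M_0+M_-$ and $R'=R_0+R_+$. By (7) and monotonicity, $m_p$ increases if the chain is replaced by the sequence

$$\text{resistor }R_-,\quad\text{capacitor }M',\quad\text{window},\quad\text{resistor }R_+,\quad\text{capacitor }M_+.$$

Deleting the last two sites increases $\Gamma$ to some $\Gamma'$, and leaves a magnetization at most $m_p^w$. Since $\Gamma\le\Gamma'$, we have $\det\Gamma/\det\Gamma'\le\Gamma_{**}/\Gamma'_{**}$, where $*$ is the capacitor $M'$.

By (6), these two entries are proportional to $\int d\eta/Y_*$ and $\int d\eta/Y'_*$. Fact (ii) gives

$$Y'_*\le2\eta^2M'+\frac1{R_-},\qquad\frac1{Y_*}\le\frac1{\eta^2M'+1/(2R')}+\frac1{1/R_-+\eta^2M_+/2}.$$

Integrating over $\eta$ proves the claim. ∎

***The upper bound in (3).*** Set the fields to zero on four bonds at distance about $r/3$ from $0$ and from $r$. This increases $D(p,q)$ and factorizes it into $m_pm_q$. The two neighborhoods are independent. By (5) it is therefore enough to show

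$$\mathbb E(m_{-1}m_0)^\nu\le Cr^{-\nu/4}(1+r/\xi)^{\nu/4-1}.\tag{10}$$

For $r\le C\xi$ this is Lemma 2(a) with $\ell\asymp r$. Otherwise let $\ell$ be the least even integer $\ge\xi$, and let $\omega$ be the sum of the two roughnesses.

Consider the walks $Z^\pm_n=V_{\pm(\ell+1+n)}-V_{\pm(\ell+1)}$. They are independent of each other and of $\omega$. For each of them and $k\ge1$ define the following quantities.

- $\tau_k$ is the first time the range of the walk reaches $2^k$, with $\tau_0=0$ and $\Delta_k=\tau_k-\tau_{k-1}$.
- $X_k$ is the maximum up to time $\tau_k$. The minimum is then $X_k-2^k+O(1)$.
- $o_k$ is the largest oscillation over at most $\ell$ consecutive steps in $[\tau_{k-1},\tau_k]$.

Put $\gamma_k=\sum_\pm[o^\pm_k+\ln(2+\Delta_k^\pm/\ell)]$. Let $\mathbb E_k$ denote expectation given both walks up to their times $\tau_{k-1}$.

By optional stopping, $\Delta_k/(4^k\xi)$ has a uniform conditional exponential tail. Covering the interval by blocks of $2\ell$ steps and using Wald's identity gives $\mathbb E_ke^{2o_k}\le C4^k$. Hence $\mathbb E_ke^{\gamma_k}\le C^k$.

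If $\tau_k\ge\ell$, the sums of $e^{2Z}$ and $e^{-2Z}$ over either sublattice up to time $\tau_k$ equal

$$\ell\,e^{2X_k}\quad\text{and}\quad\ell\,e^{2(2^k-X_k)}$$

up to factors $\exp(C\sum_{j\le k}\gamma_j)$. For the upper bounds, count the terms. For the lower bounds, keep $\ell$ consecutive terms around the extremum.

The roles of $M$ and $R$ are exchanged between $p=0$ and $p=-1$. Apply Lemma 3 to $m_0$ if $X^+_k\ge X_k^-$, and to $m_{-1}$ otherwise. With Lemma 2(a) this gives

$$m_{-1}m_0\le C\ell^{-1/4}e^{C\omega}\min\Big\{1,\ \exp\Big(C\sum_{j\le k}\gamma_j-|X^+_k-X^-_k|\Big)\Big\}\tag{11}$$

whenever $\tau^\pm_k\le r/4$. If one of the $\tau_k^\pm$ is below $\ell$, then $\sum_{j\le k}\gamma_j\ge2^k$, and (11) follows from Lemma 2(a) alone.

Choose $w_k=\epsilon2^{-k/2}$ with $\epsilon$ small, so that in particular $\sum w_k\le\nu$. Let $k_*$ be the last admissible $k$ in (11). The $\nu$th power of the smallest of the minima in (11) is at most their product with exponents $w_k$. For every $n\le k_*$ it is therefore at most

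$$\prod_{k\le n}\zeta_k,\qquad\zeta_k=\exp\big(Cw_k\gamma_k-w_k|X^+_k-X^-_k|\big).$$

At time $\tau_{k-1}$ each walk sits at an extremum, say its maximum. Let $0<s<2^{k-1}-C$. Up to $O(1)$ shifts of the barriers, $X_k\ge X_{k-1}+s$ means that the walk gains $s$ before it loses $2^k-s$. This has probability $1-s2^{-k}+O(2^{-k})$. Also $X_{k-1}\le X_k\le X_{k-1}+2^{k-1}+C$.

So the conditional law of $X_k$ is the sum of two parts. One has mass at most $\frac12+O(2^{-k})$, and the other gives every unit interval mass $O(2^{-k})$. The case of a minimum is symmetric. Independence of the two walks yields

$$\mathbb E_ke^{-w_k|X_k^+-X_k^-|}\le\tfrac14+C/(w_k2^k).$$

Jensen's inequality gives $\mathbb E_ke^{Cw_k\gamma_k}\le1+Ckw_k$. Therefore

$$\mathbb E_k\zeta_k\le\tfrac14\,(1+Ck2^{-k/2}),\qquad\mathbb E_k\zeta_k^2\le C,$$

and $\mathbb E\prod_{k\le n}\zeta_k\le C4^{-n}$.

Choose $4^n\asymp r/\xi$. It remains to treat the events $k_*=k<n$, on which $\tau^+_{k+1}+\tau^-_{k+1}>r/4$. Cauchy–Schwarz at the single step $i\le k+1$ gives

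$$\mathbb E\Big[\Delta_i^2\prod_{j\le k}\zeta_j\Big]\le C4^{-k}(4^i\xi)^2.$$

By Minkowski's inequality the event $k_*=k$ contributes at most $C4^k\xi^2/r^2$. The sum over $k<n$ is $O(\xi/r)$, which proves (10).

***The lower bound in (3).*** We first give a deterministic criterion.

**Lemma 4.** Let $[a,b]$ be a subchain with free ends, containing disjoint windows around $p$ and $q$ of roughness at most $A$. Put the capacitors on the sublattice of $p+1$. Let $M,R$ be the totals of $[a,b]$. Let $M_-,R_-$ be the totals to the left of the first window, and $M_+,R_+$ those to the right of the second. If

$$M_-\le A\ell\rho_{p+1},\qquad R_+\le A\ell\rho_q,\qquad R\le AR_-,\qquad M\le AM_+,\tag{12}$$

then $D(p,q)\ge c\ell^{-1/4}$.

*Proof.* By Griffiths' inequality we may cut the chain down to $[a,b]$. This is a ladder grounded on the left and open on the right. After a change of signs, $h^2$ acts on the capacitors as a matrix $T>0$ with nonpositive off-diagonal entries. The vector $z=\sqrt\rho$ satisfies $Tz\ge0$ and $T^{-1}z\le MRz$ entrywise. Put

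$$\Lambda=T^{1/2}=\frac2\pi\int_0^\infty T(T+\eta^2)^{-1}d\eta.$$

Let $J$ be the set of capacitors in $[p+1,q+1]$. Let $u$ equal $e_{q+1}$ on $J$ and satisfy $\Lambda u=0$ off $J$.

The matrix $U_{[p+1,q]}$ is $B_J(\Lambda^{-1})_J$ with column $q+1$ deleted, where the rectangular block $B_J$ of $h$ has kernel spanned by $z|_J$. Append the row $e_{q+1}^T$ and factor out $(\Lambda^{-1})_J$. This gives

$$D(p,q)=\beta\,\det(\Lambda^{-1})_J\,\langle u,\Lambda z\rangle,\tag{13}$$

where $\beta>0$ depends only on the weights in $[p+1,q+1]$.

Now add a leak $\kappa^2\rho_n$, with $\kappa^2=1/(MR)$, to each capacitor to the right of the second window. Mark the new quantities by primes. By Stieltjes' continued-fraction theorem, the leaky part has the same admittance as an ordinary ladder ending in a resistor. So (13) with primes is the correlation $D'$ of an Ising chain whose right end is fixed.

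Operator monotonicity gives $\det(\Lambda'^{-1})_J\le\det(\Lambda^{-1})_J$. The entries of $(T+\eta^2)^{-1}$ are nonnegative and decrease under the leak. Hence $\Lambda\le\Lambda'$ entrywise, both have nonpositive off-diagonal entries, and $0\le u'\le u$. Furthermore

$$(T'+\eta^2)^{-1}(T'-T)z\le\frac{\kappa^2z}{\kappa^2+\eta^2},\qquad T(T+\eta^2)^{-1}z\ge\Big(1-\frac{\eta^2}{\kappa^2}\Big)_+z.$$

Integration gives $\Lambda'z\le\Lambda z+\kappa z$ and $\Lambda z\ge4\kappa z/(3\pi)$. Thus $D'\le4D$.

Fix the left end too, by appending a capacitor whose size will tend to infinity. In that limit the correlation tends to $D'$, and it is always at least $m_pm_q$. It suffices to bound each magnetization below, uniformly in the size of this capacitor.

We reduce the chain outside each window to at most four sites per side, in a way that lowers $f$ and $g$. Write $s=\eta^2$.

- On the left of either window, keep the first resistor and the appended capacitor. Move all other capacitors to just behind that resistor. The resulting admittance is at most $sM_-+1/R_-$ for $p$, and at most $sM+1/R_-$ for $q$.
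- On the right of the window of $p$, keep the first capacitor and the leaks, and delete the other capacitors. The admittance is at least $(R+1/(\kappa^2M_+))^{-1}\ge c/R$.
- On the right of the window of $q$, keep the first capacitor and move the others, with their leaks, to the far end. The admittance is at least $(R_++1/((s+\kappa^2)M_+))^{-1}$.

In each case $fg=Y_{\rm right}/Y_{\rm left}$, the ratio of the admittances seen from the cut. Normalize the weights in the window considered to be of order one. For $\eta\le1/\ell$, (7) and (12) give

$$Y_{\rm left}\le C(s\ell+1/R)\le CY_{\rm right}\qquad\text{at }p,$$

$$Y_{\rm left}\le C\min(1/\ell,\ sM+1/R)\le CY_{\rm right}\qquad\text{at }q.$$

Lemma 2(b) now applies at both cuts. ∎

For bounded $r$, the lower bound in (3) follows from Griffiths' inequality and compactness. For larger $r\le C\xi$, take $\ell\asymp r$ with $\ell\le r/3$. With probability at least $1/2$, the roughnesses and $\max_{[-r,2r]}|V|$ are bounded. Lemma 4 then applies to both factors in (5).

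For $r/\xi$ large, take $\ell\asymp\xi$ again. We realize the usual picture of a singlet joining two extrema of $V$ [8]. Call a walk $Z$ *good to height* $\Theta\ge1$ if three conditions hold.

1. $|Z_n|\le A(n/\ell)^{1/3}$ for $n\le2\ell+2$.
2. After that it gains $\Theta$ before it loses $1$, at a time $\tau\le A\ell\Theta^2$.
3. $\sum_{n\le\tau}e^{-2Z_n}\le A\ell$.

For large fixed $A$ this has probability at least $c/\Theta$. To see this, restart the walk after the initial segment and let $\tau$ be its exit time from $(-1,\Theta)$. Exit at the top has probability $\asymp1/\Theta$, and probability at most $(Z_n+C)/\Theta$ from height $Z_n$. Optional stopping gives $\mathbb E\tau\le C\xi\Theta$. It also gives $\mathbb E\sum_{n<\tau}e^{-Z_n}\le C\xi$, because $e^{-Z_n}$ is bounded before $\tau$ and has drift at least $c\delta^2e^{-Z_n}$.

Conditionally on exit at the top, the means of $\tau$ and $\sum e^{-2Z_n}$ are therefore $O(\xi\Theta^2)$ and $O(\xi)$. Markov's inequality proves the claim.

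Take $\Theta=\epsilon\sqrt{r/\xi}$, with $\epsilon$ so small that $A\ell\Theta^2\le r/3$. Impose three requirements.

- The inward walks $V_n$ and $V_r-V_{r-n}$ are good to height $\Theta$.
- Between their stopping points, $V$ stays within $\Theta/2$ of its value at the left one.
- The outward walks $V_{-n}$ and $V_r-V_{r+n}$ are good to height $3\Theta$, and then move by at most $A$ during $\ell$ further steps.

The four walks use disjoint bonds. The second requirement has conditional probability at least $c$ by the invariance principle. The whole event thus has probability at least $c\Theta^{-4}\asymp(\xi/r)^2$.

On this event $V_r\le3\Theta$. Since $re^{-\Theta}\le C\ell$, we also have

$$\sum_{n=0}^re^{-2V_n}\le C\ell,\qquad\sum_{n=0}^re^{2(V_n-V_r)}\le C\ell.$$

For $p=-1$ the capacitors are $e^{2V}$, and (12) holds with $a$ and $b$ about $2\ell$ outside $[0,r]$.

For $p=0$ the capacitors are $e^{-2V}$, and we take $a,b$ at the far ends of the outward walks. Condition 3 gives the first two inequalities of (12). The final $\ell$ steps give $R_-\ge c\ell e^{2V_r}$ and $M_+\ge c\ell$, hence the other two.

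Thus $\mathcal C_r\ge c\xi^{-1/2}$ with probability at least $c(\xi/r)^2$. This completes the proof of Theorem 1.

***The scaling function.*** By the invariance principle in Hölder spaces and Skorokhod's representation, we may assume that $V_{rt}\to v(t)=\sqrt x\,\mathcal B(t)$ locally uniformly, with locally bounded $\frac13$-Hölder norms. Almost surely $\int_0^\infty e^{\pm2v}=\infty$. We fix such a sequence, and constants may now depend on it. We show that each factor in (5), divided by its pure value $D^0$, converges.

Let $G=(\eta+ih)^{-1}$. For $j-i$ positive and odd,

$$|U_{ij}|=\frac2\pi\int_0^\infty|G_{ij}|\,d\eta,\qquad|G_{ij}|=\frac{\sqrt{\rho_i\rho_j}}{1+y^-_iy^+_{i+1}}\prod_{k=i+2,i+4,\dots,j-1}\frac1{1+\eta\rho_ky^+_{k+1}}.$$

The sign of $U_{ij}$ does not depend on the couplings. A change of signs makes the pure matrix $U^0_{ij}=2/(\pi(i-j))$. Put $N=U-U^0$.

Let $i,j=O(r)$ and $d=|i-j|$. For $\eta\le1/r$ we have $|G_{ij}|\le C$. For $\eta\ge1/r$, (8) gives $|G_{ij}|\le Ce^{-c\bar\eta d}/(1+\eta^2)$. It also gives $|\ln|G_{ij}/G^0_{ij}||\le C(1+\bar\eta d)(r\bar\eta)^{-1/6}$. Integrating,

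$$|U_{ij}|\le C/d,\qquad|N_{ij}|\le Cr^{-1/6}d^{-5/6}.\tag{14}$$

At $\eta=u/r$, the recursion for $y^\pm$ is an Euler scheme for the linear system with matrix $\frac u2\begin{pmatrix}0&e^{2v}\\e^{-2v}&0\end{pmatrix}$. By (iii), the dependence on distant sites vanishes uniformly. Hence $y^\pm$ converges on each sublattice. By dominated convergence, $rN_{ij}$ converges whenever $i/r$ and $j/r$ tend to distinct points.

We also need the tail estimate

$$\lim_{t\to\infty}\ \limsup_{r\to\infty}\ \max_{0\le i\le r}\ r\sum_{|k|>tr}U_{ki}^2=0.\tag{15}$$

Split the integral $\operatorname{sgn}h=\frac2\pi\int h(h^2+\eta^2)^{-1}d\eta$ at $\eta_0=\epsilon/r$. The lower part is $\frac2\pi\arctan(\eta_0/h)$. By (6) and (7), its $i$th column has squared norm at most

$$\eta_0^2(h^2+\eta_0^2)^{-1}_{ii}\le\rho_i\,(\eta_0^2R+1/M),$$

for any segment starting at $i$. A sufficiently long segment of length $O(r)$, followed by a small $\epsilon$, makes this an arbitrarily small multiple of $1/r$.

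For the upper part, pair the equation $(\eta+ih)Ge_i=e_i$ with the weighted solution and take real parts. This is the Combes–Thomas estimate

$$\sum_k(1+\eta)^{c|k-i|}|G_{ki}|^2\le2G_{ii}/\eta\le C_\epsilon/\eta.$$

So the upper part has norm at most $C_\epsilon(tr)^{-1/2}$ on $|k|>tr$, which proves (15).

From now on $U,U_0,N$ denote the $n\times n$ restrictions of $U,U^0,N$ to $[p+1,q]$. We identify a matrix with the operator on $L^2(0,1)$ whose step kernel is $n$ times its entries. Let $d(s)=\min(s,1-s)$.

Call a sequence of kernels *tame* if it converges at every point and is bounded by $Cd(s)^{-1/2}d(t)^{-11/24}$. For a tame sequence $k$, the determinants $\det(1+k)$ converge. This follows from Hadamard's inequality and dominated convergence in the Fredholm series.

The pure matrix is the Cauchy matrix $(U_0)_{ij}=1/(\pi(i-j+\frac12))$, $0\le i,j<n$. Its inverse is $(U_0^{-1})_{ji}=a_jb_i(U_0)_{ij}$, where, in terms of Euler's gamma function,

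$$a_j=\frac{\Gamma(j+\frac12)\Gamma(n-j+\frac12)}{\Gamma(j+1)\Gamma(n-j)},\qquad b_i=\frac{\Gamma(i+\frac32)\Gamma(n-i-\frac12)}{\Gamma(i+1)\Gamma(n-i)}.$$

By Stirling's formula, the kernel of $Q=U_0^{-1}-U_0^T$ converges off the diagonal and is bounded by $C(d(s)d(t))^{-1/2}$. Near the diagonal one uses $a_jb_i-1=O((1+|i-j|)/\min(j+1,n-j))$.

Put $P=1-U^TU$, $P_0=1-U_0^TU_0$ and $P_0'=1-U_0U_0^T$. Orthogonality on the whole line expresses their entries as sums over sites outside $[p+1,q]$. The kernel of $P_0'$ converges and obeys the same bound as $Q$. By (14) and (15), the kernel of $P-P_0$ converges and is bounded by a constant times

$$1+\int_0^1\Big[\frac{1}{(d(s)+u)^{5/6}\,(d(t)+u)}+(s\leftrightarrow t)\Big]du\le C\,(d(s)d(t))^{-11/24}.$$

Also $\int_0^1d(u)^{-1/2}|u-t|^{-5/6}du\le Cd(t)^{-1/3}$. Hence $P-P_0$, $QN$ and $N^TP_0'N$ are tame.

By (14), $N$ converges in norm to a compact operator. The contractions $U_0$ and $U_0^T$ converge strongly, to the finite Hilbert transform and its adjoint. So $N^TU_0$ converges in norm to a compact operator. We can therefore choose a smooth, compactly supported, finite-rank kernel $F$ such that the limit of

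$$S=1+N^TU_0+F$$

is invertible. With $L=U^T+Q+FU_0^{-1}$, direct multiplication gives $LU_0=S$ and

$$LU=1+P_0-P+QN+F+FU_0^{-1}N,$$

$$SS^T=1+P_0-P-N^TP_0'N+F+F^T+FU_0^TN+N^TU_0F^T+FF^T.$$

The terms containing $F$ are tame, because Hilbert transforms of smooth compactly supported functions converge uniformly. Thus both determinants in

$$\frac{D(p,q)}{D^0}=\frac{|\det LU|}{\sqrt{\det SS^T}}\tag{16}$$

converge. The denominator stays away from zero, since $SS^T\ge c$ and $SS^T-1$ has bounded trace and Hilbert–Schmidt norm.

The limit of (16) depends only on $v$ and on the parity of $p$. Changing the parity replaces $v$ by $-v$. This defines $\mathcal D(\pm v)$, with $\mathcal D(0)=1$.

In the pure chain $r^{1/2}\mathcal C_r\to A_0$ [12], so (5) gives the stated limit in distribution. Theorem 1 supplies uniform integrability of all powers, and the bounds on $\tilde c$. Continuity of $\tilde c$ follows because (4) holds along every sequence with $r/\xi\to x$. This proves Theorem 2.

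To conclude, the crossover in model (1) is governed by the single length $\xi=1/\operatorname{Var}(\ln\lambda)$. The $r^{-2}$ tail has no logarithmic correction, and its amplitude is of order $\delta^{-3}$. The lengths $600$, $140$ and $54$ fitted in [2] for $W=0.25$, $0.5$ and $0.75$ agree with this: multiplied by $\delta^2$ they give $12.9$, $13.3$ and $14.2$.

We have not shown that $x^{3/2}\tilde c(x)$ has a limit, only that it stays between positive constants for $x\ge1$. Our scaling function is that of the infinite chain, rather than its finite-size version in [2]. The endpoint $W=1$, where $\ln\lambda$ is unbounded, and the interacting XXZ chain are not covered.

---

[1] K. Hamacher, J. Stolze and W. Wenzel, Phys. Rev. Lett. **89**, 127202 (2002).

[2] N. Laflorencie and H. Rieger, Comment on Ref. [1], arXiv version of December 2002.

[3] D. S. Fisher, Phys. Rev. B **50**, 3799 (1994).

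[4] N. Laflorencie, H. Rieger, A. W. Sandvik and P. Henelius, Phys. Rev. B **70**, 054430 (2004); C. A. Doty and D. S. Fisher, Phys. Rev. B **45**, 2167 (1992).

[5] J. C. Getelina and J. A. Hoyos, arXiv:1910.00631.

[6] E. Lieb, T. Schultz and D. Mattis, Ann. Phys. (N.Y.) **16**, 407 (1961).

[7] P. Pfeuty, Ann. Phys. (N.Y.) **57**, 79 (1970).

[8] F. Iglói, R. Juhász and H. Rieger, Phys. Rev. B **61**, 11552 (2000); P. Le Doussal, C. Monthus and D. S. Fisher, Phys. Rev. E **59**, 4795 (1999).

[9] The inequalities follow from the classical ones by the Trotter formula. See J. Ginibre, Commun. Math. Phys. **16**, 310 (1970); T. Miyao, J. Stat. Phys. **164**, 255 (2016).

[10] F. J. Dyson, Phys. Rev. **92**, 1331 (1953).

[11] D. Chelkak, C. Hongler and R. Mahfouf, arXiv:1904.09168, Theorem 1.1.

[12] T. T. Wu, Phys. Rev. **149**, 380 (1966); B. M. McCoy, Phys. Rev. **173**, 531 (1968).
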